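\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ft}{\widehat}
\newcommand{\lt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\p}{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Summation formulas with integer weights and fake number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

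\begin{abstract}
We construct Fourier summation formulas whose weights are governed by a prescribed finite set. The main example imitates a Galois extension of $\Q$. Let $G$ be a finite simple group with no nontrivial irreducible representation of dimension below $10^9$. We attach conjugacy classes $\Fr_p$ of $G$ to the primes, distributed according to Chebotarev's law, so that for every nontrivial irreducible representation $V$ the Euler product
$$
\prod_p \det(1-\Fr_p\,p^{-s}\mid V)^{-1}
$$
(with one ramified factor) is entire, satisfies Artin's functional equation, and vanishes at $s=3/4$. Thus the Riemann hypothesis does not follow from the functional equation, the Euler product and the Ramanujan bound, even when integrality, positivity and closure under tensor products are added. The same construction gives a nonperiodic crystalline measure with masses $\pm1$ that equals its own Fourier transform. All results are unconditional.
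\end{abstract}

\maketitle

\section{Introduction}

A summation formula computes one quantity twice, from a test function and from its Fourier transform $\ft\p(\xi)=\int_\R\p(x)e^{-2\pi ix\xi}dx$. The model is Poisson's identity
$$
\sum_{n\in\Z}\ft\p(n)=\sum_{n\in\Z}\p(n).
$$
Gon\c{c}alves \cite{G} and Gon\c{c}alves and Vedana \cite{GV} call $(\mu,a)$ a Fourier summation pair (FS-pair) when $\int\ft\p\,d\mu=\sum_x a(x)\p(x)$ for all $\p\in C_c^\infty(\R)$. Under mild growth conditions they identify these pairs with almost periodic functions in a generalized Nevanlinna class, and Vedana \cite{Ve} treats formulas with nodes in a strip. One motivation is Dyson's suggestion \cite{Dy} that a classification of this kind, applied to the Guinand--Weil explicit formula, might lead to the Riemann hypothesis.

The correspondence in \cite{GV} is linear, so it does not detect what is special about the formulas of arithmetic: their weights are discrete. In the explicit formula of a number field, zeros are counted with integer multiplicities, and the weight of a prime is fixed by its splitting type. The question behind Dyson's suggestion is whether such discreteness makes a summation formula rigid.

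There is much evidence that it does. Fourier quasicrystals with positive integer masses are algebraic objects. On the line this is the work of Kurasov and Sarnak \cite{KS}, Olevskii and Ulanovskii \cite{OU} and Alon, Cohen and Vinzant \cite{ACV}; in higher dimensions see Wei \cite{We} and Alon and Kummer \cite{AK}. For $L$-functions there are the converse theorems of Hamburger, Hecke and Weil (see \cite{Pe}, and \cite{BLZ} for recent work without twists), and the classification of the Selberg class \cite{Se} in degrees below $2$ by Kaczorowski and Perelli \cite{KP}. The axioms of Farmer, Pitale, Ryan and Schmidt \cite{FPRS} refine Selberg's and are expected to characterize automorphic $L$-functions.

The known flexible constructions all give something up. The function of Davenport and Heilbronn \cite{DH} has no Euler product. Hecke's infinite-dimensional spaces of solutions of a functional equation (see \cite{Pe}) and the summation formulas of Kulikov, Nazarov and Sodin \cite{KNS} come with no control on the arithmetic of their coefficients. The Beurling systems of Diamond, Montgomery and Vorhauer \cite{DMV} and the Helson zeta functions of Seip \cite{Sei} and Bochkov \cite{Bo} have prescribed zeros, in the last case with finitely many values at the primes, but no functional equation.

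Our aim is to show that in large degree nothing has to be given up. One can choose every Euler factor from a fixed finite list, obtain exact functional equations for a whole system of $L$-functions at once, and prescribe zeros off the critical line. We know of no earlier construction that imposes a functional equation on Euler factors chosen from a finite list.

\section{Main results}

We write $s=\sigma+it$ and $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. For $d\ge10^9$, a \emph{$d$-configuration} is a finite set $Z$ in the strip $10/d<\sigma<1-10/d$ that avoids the line $\sigma=1/2$ and is stable under $s\mapsto\ov s$ and $s\mapsto1-s$. An example is $\{1/4,3/4\}$.

\subsection*{Fake Galois extensions}
Let $G$ be a finite group and let $\X$ be the set of its nontrivial irreducible characters. Fix $\iota_\infty\in G$ with $\iota_\infty^2=1$, an element $\iota\neq1$, and a prime $\ell$ congruent to $1$ modulo the order of $\iota$. Given conjugacy classes $(\Fr_p)_{p\ne\ell}$ and a representation $V$ with character $\chi$, put
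\begin{align*}
L(s,\chi)&=(1-\ell^{-s})^{-\dim V^\iota}\prod_{p\ne\ell}\det(1-\Fr_p\,p^{-s}\mid V)^{-1},\\
\Lambda(s,\chi)&=\ell^{\,s\codim V^\iota/2}\;\Gamma_\R(s)^{\dim V^{\iota_\infty}}\,\Gamma_\R(s+1)^{\codim V^{\iota_\infty}}L(s,\chi).
\end{align*}
These would be the Artin $L$-functions of a Galois extension of $\Q$ with group $G$ and complex conjugation $\iota_\infty$, ramified only at $\ell$, with inertia and decomposition group $\langle\iota\rangle$ there. The trivial character gives $\zeta(s)$. By \emph{root numbers} we mean any numbers $(W_\chi)_{\chi\in\X}$ with $|W_\chi|=1$ and $W_{\ov\chi}=\ov{W_\chi}$.

\begin{theorem}[Fake Galois extensions]\label{thm:galois}
Let $G$ be a finite simple group with $d:=\min_{\chi\in\X}\chi(1)\ge10^9$, and let $Z$ be a $d$-configuration. For every sufficiently large $\ell$ as above, and any root numbers, there are continuum many sequences $(\Fr_p)$ with the following properties.
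\begin{itemize}
\item[(I)] For every $\chi\in\X$, the function $\Lambda(s,\chi)$ is entire of order at most one, is bounded in vertical strips, and satisfies $\Lambda(s,\chi)=W_\chi\Lambda(1-s,\ov\chi)$.
\item[(II)] For every conjugacy class $\mathcal C$,
$$
\#\{p\le x:\Fr_p=\mathcal C\}=\frac{|\mathcal C|}{|G|}\,\pi(x)+O\big(xe^{-(\log x)^{3/4}}\big).
$$
\item[(III)] For every $\chi\in\X$, the function $L(s,\chi)$ vanishes on $Z$.
\end{itemize}
\end{theorem}

The alternating groups $A_n$ with $n>10^9$ qualify. Since $L(s,\chi+\chi')=L(s,\chi)L(s,\chi')$, all Rankin--Selberg products and symmetric powers of these $L$-functions also have the expected continuation, poles and functional equation. By (II), the functions $L(s,\chi)$, $\chi\in\X$, satisfy Selberg's orthonormality relations. There are only countably many number fields, so all but countably many of the sequences differ at infinitely many primes from the Frobenius classes of every true extension.

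\subsection*{Weights $\pm1$}
The group with two elements gives the following.

\begin{theorem}\label{thm:signs}
Let $d\ge10^9$ be real and let $\ep=\pm1$.
\begin{itemize}
\item[(I)] Let $Z$ be a $d$-configuration. For every large $Q$ there are continuum many completely multiplicative $f:\N\to\{\pm1\}$ for which $L(s)=\sum f(n)n^{-s}$ vanishes on $Z$ and $\Lambda(s)=Q^s\Gamma(ds/2)L(s)$ is entire of order at most one, with $\Lambda(s)=\ep\Lambda(1-s)$.
\item[(II)] For every small $c>0$ there are continuum many completely multiplicative $f:\N\to\{\pm1\}$ for which
$$
\mu=\sum_{n\ge1}f(n)\big(\delta_{cn^{1/d}}+\delta_{-cn^{1/d}}\big)\qquad\text{satisfies}\qquad\ft\mu=\ep\mu .
$$
\end{itemize}
\end{theorem}

The functions in (I) belong to the Selberg class. Hence the Riemann hypothesis and the degree conjecture for that class fail even among series with coefficients $\pm1$.

\subsection*{The general statement}
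Both theorems are cases of one result.

\begin{definition}
Let $d\ge10^9$ and $\la=d/2$. An \emph{admissible factor} of degree $d$ is a function $\ga$ that is holomorphic and zero-free in a neighborhood of the half-plane $\sigma\ge1-5/\la$, is real on the real axis, and satisfies, for some real $c$,
\begin{equation}\label{eq:adm}
\frac{\ga'}{\ga}(s)=\la\log s+c+O(1/|s|)\qquad(\sigma\ge1-5/\la).
\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
Let $G$ be a nontrivial finite group, let $0<\kappa\le1$ and $n_0\ge0$, and for each $\chi\in\X$ let $\ga_\chi=\ga_{\ov\chi}$ be an admissible factor. There is $Q_0$ with the following property. Take numbers $Q_\chi=Q_{\ov\chi}\ge Q_0$, root numbers $W_\chi$, and a set $S$ of at most $n_0$ primes. For $p\in S$ take any factors
$$
L_p(s,\chi)=\prod_{j=1}^{\chi(1)}(1-\beta_{p,\chi,j}\,p^{-s})^{-1},\qquad|\beta_{p,\chi,j}|\le1,\quad\beta_{p,\ov\chi,j}=\ov{\beta_{p,\chi,j}}.
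$$
Then there are continuum many sequences $(\Fr_p)_{p\notin S}$ of conjugacy classes such that, for every $\chi\in\X$, the function
$$
\Lambda(s,\chi)=Q_\chi^s\,\ga_\chi(s)\prod_{p\in S}L_p(s,\chi)\prod_{p\notin S}\det(1-\Fr_p\,p^{-s}\mid V_\chi)^{-1}
$$
extends to an entire function of order at most one that decays exponentially in vertical strips, and
$$
\Lambda(s,\chi)=W_\chi\Lambda(\kappa-s,\ov\chi),\qquad\sum_{p\le x,\ p\notin S}\chi(\Fr_p)\ll xe^{-(\log x)^{3/4}}.
$$
\end{theorem}

The constant $10^9$ has not been optimized, but some lower bound is needed by \cite{KP}. We claim nothing about twists by Dirichlet characters, and the results say nothing about the zeros of genuine $L$-functions.

The proof turns the functional equation into a stability problem. We build a Volterra operator $\D$ such that the coefficients of any Dirichlet series can be written as $B-\D B$, and the functional equation holds whenever $B$ grows slowly. Because $\D$ looks only at the past, the Euler factors can be chosen one after another. The primes already treated determine a small signal, and the next ones are drawn at random with that signal as their mean. Rounding errors are passed on to later primes.

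Several ingredients are borrowed. The feedback principle is that of sigma-delta quantization, as developed by Daubechies and DeVore \cite{DD} and G\"unt\"urk \cite{Gu}. The operator $\D$ is a version of the approximate functional equation \cite[\S5.2]{IK}, with a kernel suggested by the Sonine spaces of de Branges \cite{dB}. Random choices of primes appear in \cite{DMV}, and oversampling plays a similar role in \cite{KNS}. The proof of Lemma \ref{lem:mean} follows a pattern familiar from the study of primes in short intervals \cite{HB}.

\section{The class of admissible factors}

By Stirling's formula,
\begin{equation}\label{eq:example}
\ga(s)=\frac1{q(s)}\prod_j\Gamma(\la_js+\mu_j),\qquad\la_j>0,\quad\mu_j\ge0,
\end{equation}
is admissible of degree $d=2\sum\la_j$ if $d\ge10^9$ and $q$ is a real polynomial with no zeros in $\sigma\ge1-10/d$. The polynomial $q$ is how zeros will be prescribed.

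\begin{lemma}\label{lem:gamma}
Let $\ga$ be admissible. There is $A>0$ such that the following hold for $s,s'$ in the half-plane $\sigma\ge1-5/\la$.
\begin{itemize}
\item[(i)] If $\re s'=\re s$, then $|\ga(s')/\ga(s)|\ll e^{\pi\la|s'-s|/2}(2+|s'-s|)^A$.
\item[(ii)] If $s'-s=a\in[-3,3]$, then $|\ga(s')/\ga(s)|\ll|s|^{\la a}$.
\item[(iii)] In each vertical strip, $|\ga(s)|\ll e^{-\pi\la|t|/2}(2+|t|)^{O(1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:adm}, $\partial_\sigma\log|\ga|=\la\log|s|+O(1)$ and $\partial_t\log|\ga|=-\la\arg s+O(1/|s|)$. Integrate these relations. Use that $|\arg s|\le\pi/2$, that $\arg s=\pm\pi/2+O(1/|t|)$ in a strip, and that the integral of $1/|s|$ over a vertical segment of length $l$ is $O(\log(2+l))$.
\end{proof}

Fix a real $\phi\in C_c^\infty((2,3))$ with integral $1$, and set
$$
\Phi(z)=\int\phi(u)e^{-zu}du,\qquad K(z)=\frac{\ga(2+z)}{\ga(2)}\cdot\frac{\Phi(z)}z .
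$$
In $\re z\ge-1$ the only singularity of $K$ is a simple pole at $0$ with residue $1$. For every $L$,
\begin{equation}\label{eq:Phi}
|\Phi(z)|\ll_Le^{-2\re z}(1+|z|)^{-L}\qquad(\re z\ge-1).
\end{equation}
Together with Lemma \ref{lem:gamma}(iii), this gives
\begin{equation}\label{eq:K}
|K(z)|\ll_Le^{-\pi\la|\im z|/2}(2+|z|)^{-L}
\end{equation}
when $\re z\ge-1$ is bounded and $|z|\ge1/\la$. The choice of $K$ matters because, as $\re z\to+\infty$, it grows no faster than $\ga$ itself. This is what will make $\D$ a Volterra operator.

\section{Preliminaries}

In this section we fix an admissible factor $\ga$ and numbers $0<\kappa\le1$, $Q\ge1$ and $|W|=1$. We write
$$
\ga_Q(s)=Q^s\ga(s),\qquad F^*(s)=\ov{F(\kappa-\ov s)},\qquad\om(u)=e^{-u^{3/4}},\qquad\al=10^{-8}.
$$
Note that $\al\ge5/\la$. Unless we say otherwise, implied constants do not depend on $Q$ or $W$.

Measures are complex Radon measures on $[0,\infty)$, and a function is identified with the measure having that density. We write $\|B\|$ for total variation and $\lt B(z)=\int e^{-zu}dB(u)$ for the Laplace transform. The series $\exp B=\sum_kB^{*k}/k!$ converges in total variation on bounded intervals. If $Y$ is a locally bounded function, then $\log(\delta_0-Y)=-\sum_{k\ge1}Y^{*k}/k$ converges locally uniformly. The usual identities between $\exp$ and $\log$ hold.

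The first lemma extends a compactly supported measure to an exact solution of the functional equation without changing anything to the left of its support.

\begin{lemma}[One-sided extension]\label{lem:ext}
Let $m\ge0$, let $\nu$ be a measure supported in $[a,m+2]$ with $0\le a\le m+2$, and let $f(s)=\lt\nu(s-1)$. Define
$$
I(s)=\frac1{2\pi i}\int_{\re w=c}\ga_Q(w)f(w)K(w-s)e^{-m(w-s)}dw\qquad(c>\max\{1,\sigma\}),
$$
and put $\Psi=I+WI^*$ and $R=\Psi/\ga_Q-f$. Then $\Psi$ is entire and $\Psi=W\Psi^*$. For $1-1/\la\le\sigma\le2$,
\begin{equation}\label{eq:R}
|R(s)|\ll\frac{Q^{-4/\la}e^{4m/\la}}{|s|^4}\int_\R\frac{|f(\sigma-4/\la+iv)|}{(2+|v-t|)^4}\,dv .
\end{equation}
Moreover, $R(s)=\lt r(s-1)$ for $1\le\sigma\le2$, where $r$ is a continuous function on $\R$ that vanishes on $(-\infty,a]$.
\end{lemma}

\begin{proof}
By \eqref{eq:K} and Lemma \ref{lem:gamma}(iii), the integral converges and does not depend on $c$. So $I$ is entire, and $\Psi=W\Psi^*$ is immediate.

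Fix $s$ with $\sigma\ge1-1/\la$. Let $J(z)$ be the integral defining $I(z)$, taken instead over the line $\re w=\sigma-4/\la$. The pole of $K$ gives $I(s)=\ga_Q(s)f(s)+J(s)$. The point $\kappa-\ov s$ lies to the left of the line, so $I(\kappa-\ov s)=J(\kappa-\ov s)$. Hence
$$
\ga_Q(s)R(s)=J(s)+W\,\ov{J(\kappa-\ov s)} .
$$
For $w=\sigma-4/\la+iv$, Lemma \ref{lem:gamma} gives
$$
|\ga_Q(w)/\ga_Q(s)|\ll Q^{-4/\la}|s|^{-4}e^{\pi\la|v-t|/2}(2+|v-t|)^A .
$$
The two arguments $w-s$ and $w-\kappa+\ov s$ of $K$ both have imaginary part $v-t$. The first has real part $-4/\la$. The second has real part in $[1/2,4]$ when $\sigma\le2$. Now \eqref{eq:K} yields \eqref{eq:R}. It also shows that $J(s)/\ga_Q(s)$ is bounded by the right side of \eqref{eq:R} for all $\sigma\ge1-1/\la$.

In particular $R(s)=O(|s|^{-4})$ in the strip $1-1/\la\le\sigma\le2$, so
\begin{equation}\label{eq:r}
r(u)=\frac1{2\pi i}\int_{\re s=\sigma}R(s)e^{(s-1)u}ds
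\end{equation}
is continuous, does not depend on the line chosen in that strip, and is $O(e^{-u/\la})$. By Fourier inversion, it remains only to prove that $r(u)=0$ for $u<a$. For this, constants may depend on $Q$, $m$ and $\nu$.

Let $\sigma\ge2$. The bound just obtained gives $J(s)/\ga_Q(s)\ll e^{-a\sigma}$. To estimate $I(\kappa-\ov s)$, integrate over $w=1+iv$. Lemma \ref{lem:gamma} and $|\ga(\ov s)|=|\ga(s)|$ give
$$
|\ga(2+w-\kappa+\ov s)|\ll|\ga(s)|\,|s|^{3\la}e^{\pi\la|v|/2}(2+|v|)^A .
$$
The factor $e^{\pi\la|v|/2}$ is cancelled by the decay of $\ga(w)$, and \eqref{eq:Phi} makes the integral converge. Thus $I(\kappa-\ov s)/\ga_Q(s)\ll|s|^{A'}e^{-(m+2)\sigma}$ for some $A'>0$, and therefore
$$
R(s)\ll|s|^{A'}e^{-a\sigma}\qquad(\sigma\ge2).
$$
Take an integer $N>A'+1$. Moving the line to the right shows that $\int_{\re s=2}R(s)s^{-N}e^{su}ds$ vanishes for $u<a$. Its $N$-th derivative is $2\pi ie^ur(u)$.
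\end{proof}

We now define $\D$. Fix $0\le\psi\in C_c^\infty((-1,1))$ with $\sum_{m\in\Z}\psi(u-m)=1$. Fix a real $h\in C_c^\infty((0,1))$ with $\int h=1$ and $\int uh(u)du=0$. For integers $m\ge0$ put $T_m=e^{\al m}$ and
$$
h_m(u)=\begin{cases}T_mh(T_mu)&\text{if }m\ge\frac14\log Q,\\0&\text{otherwise.}\end{cases}
$$
Given a measure $B$, let $B_m=\psi(\cdot-m)B$ and $B_m^\circ=B_m-h_m*B_m$. Apply Lemma \ref{lem:ext} to $\nu=B_m^\circ$, and call the resulting functions $I_m,\Psi_m,R_m,r_m$. Define
\begin{equation}\label{eq:D}
\D B=\sum_{m\ge0}(h_m*B_m-r_m),\qquad\text{so that}\qquad B-\D B=\sum_{m\ge0}(B_m^\circ+r_m).
\end{equation}
These sums are locally finite, because their $m$-th terms vanish for $u<m-1$.

\begin{lemma}[Properties of $\D$]\label{lem:D}
The operator $\D$ is real-linear, and replacing $(B,W)$ by $(\ov B,\ov W)$ conjugates $\D B$.
\begin{itemize}
\item[(i)] $\D B$ is continuous on $\R$, and $|\D B(u)|\le C(U,Q)\,|B|([0,u))$ for $u\le U$.
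\end{itemize}
Suppose further that $\|B_m\|\le C_0e^{C_0\sqrt m}$ for all $m$. Then:
\begin{itemize}
\item[(ii)] $\D B=\sum_{n\ge0}y_n$, where $y_n$ is continuous, is supported in $[n-1,n+2]$, and
$$
|\lt{y_n}(it)|\ll_{C_0}\mathbf 1_{n\ge\frac14\log Q}\,\frac{|\lt{B_n}(it)|}{(1+|t|/T_n)^2}+\frac{Q^{-1/\la}e^{-n/\la}}{(1+|t|)^2}.
$$
\item[(iii)] The function $\ga_Q(s)\,(B-\D B)^\sim(s-1)$, $1<\sigma\le2$, extends to an entire function $\Lambda$ that satisfies $\Lambda=W\Lambda^*$ and decays exponentially in vertical strips.
\end{itemize}
\end{lemma}

\begin{proof}
The first assertions hold because $\ga,\phi,\psi,h$ are real. For $|\re z|\le1$ we have $|\lt{B_m^\circ}(z)|\ll\|B_m\|e^{-m\re z}$. When $m\ge\frac14\log Q$ this improves by the factor $|1-\lt h(z/T_m)|\ll|z|^2T_m^{-2}$. By \eqref{eq:R},
$$
|R_m(s)|\ll Q^{-4/\la}e^{9m/\la}\|B_m\|\,|s|^{-2},
$$
with an extra factor $T_m^{-2}\le e^{-10m/\la}$ if $m\ge\frac14\log Q$. For the other $m$ we have $Q^{-3/\la}\le e^{-12m/\la}$. In both cases
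\begin{equation}\label{eq:Rm}
|R_m(s)|\ll Q^{-1/\la}e^{-m/\la}\|B_m\|\,|s|^{-2}\qquad(1-1/\la\le\sigma\le2).
\end{equation}

(i) By Lemma \ref{lem:ext}, the restriction of $B$ to $[u,\infty)$ contributes nothing to $\D B(u)$. For the restriction to $[0,u)$, use $|h_m*B_m|\ll T_m\|B_m\|$ together with \eqref{eq:r} and \eqref{eq:Rm}.

(ii) Let $r=\sum r_m$ and $y_n=h_n*B_n-\psi(\cdot-n)r$. The first term obeys the required bound because $h$ is smooth. By \eqref{eq:r} and \eqref{eq:Rm} on the line $\sigma=1-1/\la$, the Fourier transform of $e^{u/\la}r(u)$ is $O(Q^{-1/\la}(1+|t|)^{-2})$. Multiplication by $\psi(u-n)e^{-u/\la}$ convolves this transform with a function that is $O(e^{-n/\la}(1+|t|)^{-4})$. This bounds the second term.

(iii) For $1<\sigma\le2$ we may take Laplace transforms term by term in \eqref{eq:D}, so the function in question is $\sum_m\Psi_m(s)$. Given $b\ge1$, compute $I_m$ on the line $\re w=b+1$. By Lemma \ref{lem:gamma}(iii) and \eqref{eq:K},
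$$
|I_m(s)|\ll_{b,Q}\|B_m\|e^{-m}e^{-|t|}\qquad(|\sigma|\le b).
$$
Hence $\Lambda=\sum\Psi_m$ converges locally uniformly on $\C$ and has the stated properties.
\end{proof}

Next we describe the errors that our rounding procedure will produce. Let $E^m$ denote the restriction of a measure $E$ to $(m-1,m]$. For $D\ge1$, let $\E(D)$ be the set of measures
\begin{equation}\label{eq:E1}
E=P-g,\qquad P=\sum_p\sum_{j\ge1}\frac{c_{p,j}}{jp^j}\,\delta_{j\log p},\qquad|c_{p,j}|\le D,
\end{equation}
where $g$ is a measurable function with $|g|\le1$, such that for all $m\ge1$ and $t\in\R$
\begin{equation}\label{eq:E2}
|\lt{E^m}(it)|\le D\Big(\min\big\{\om(m),(1+|t|)e^{-m/3}\big\}+e^{-m/3}\sqrt{\log(2+|t|)}\Big).
\end{equation}
In the rest of this section, constants (denoted $C$ or implied) may depend on $D$. For $E\in\E(D)$ put $B^\pm=\exp(\pm E)$. We have $\|E^m\|\ll1$, so $|B^\pm|([0,u])\le e^{\ep u+C/\ep}$ for $0<\ep\le1$. Optimizing in $\ep$ gives
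\begin{equation}\label{eq:triv}
\|B^\pm_n\|\ll e^{C\sqrt n}.
\end{equation}

The next lemma is the source of stability. Its hypothesis saves only $\om(m)$ pointwise, while its conclusion saves $\om(u)^2$ even after integration over a long range.

\begin{lemma}[The Mean Value Lemma]\label{lem:mean}
Let $E\in\E(D)$, let $u$ be large, and let $T=e^{3\al u}$. If $u/3\le n\le u+2$, then
$$
\int_{-T}^T|\lt{B^\pm_n}(it)|\,dt\ll\om(u)^2 .
$$
\end{lemma}

\begin{proof}
Expand
$$
B^\pm=\sum_{k\ge0}\frac{(\pm1)^k}{k!}\sum_{m_1,\dots,m_k\ge1}E^{m_1}*\cdots*E^{m_k}.
$$
Let $B'$ be the part of this sum in which $m_1+\dots+m_k\ge n-1$ and every $m_i\le n+2$. Then $B_n^\pm=\psi(\cdot-n)B'$ and $\|B'\|\le e^{Cu}$. Multiplication by $\psi(\cdot-n)$ convolves $\lt{B'}(it)$ with a function of rapid decay, uniformly in $n$. So for every $L$,
$$
\int_{-T}^T|\lt{B^\pm_n}(it)|\,dt\ll_L\int_{-2T}^{2T}|\lt{B'}(it)|\,dt+T^{-L}e^{Cu}.
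$$
The last term is at most $e^{-u}$ if $L$ is large enough.

Put $\tau=\log T=3\al u$, $\eta=\frac12(12\tau)^{-1/4}$ and $e_m=\sup_{|t|\le2T}|\lt{E^m}(it)|$. For $m\le12\tau$ we have $\eta m\le\frac12m^{3/4}$, and $\eta\le1/6$ because $u$ is large. Hence \eqref{eq:E2} gives
\begin{equation}\label{eq:em}
\sum_{m\le12\tau}e^{\eta m}e_m\ll\sqrt\tau,\qquad\sum_{m>12\tau}e_m\ll T^{-3}.
\end{equation}
The tuples with some $m_i>12\tau$ therefore contribute $O(T^{-2}e^{C\sqrt\tau})$ to the integral, which is acceptable.

Cut each remaining tuple into three consecutive runs. The first is the shortest initial run with sum at least $2\tau$. The second is the shortest run after it with sum at least $2\tau$. Each of these has sum at most $14\tau$, so the third run has sum at least $n-1-28\tau\ge u/5$.

We claim that a run $m_1,\dots,m_j$ with sum at least $2\tau$ satisfies
\begin{equation}\label{eq:L2}
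\Big(\int_{-2T}^{2T}\prod_{i=1}^j|\lt{E^{m_i}}(it)|^2dt\Big)^{1/2}\le C^j\sqrt{j!}.
\end{equation}
Write $E^m=P^m-g^m$ and expand the product into $2^j$ terms. A term containing some $\lt{g^m}$ has norm at most $C^j$, by Plancherel's theorem for that factor and the trivial bound for the others. The remaining term is a Dirichlet polynomial $\sum b_NN^{-it}$ with $\sum|b_N|\le C^j$. A prime power whose logarithm lies in $(m-1,m]$ is at least $e^{m/2}$, so only integers $N\ge T$ occur. Also $|b_N|\le D^jj!/N$, because the Dirichlet coefficients of $(\log\zeta)^j/j!$ are at most those of $\zeta$. The mean value theorem of Montgomery and Vaughan \cite{MV} gives
$$
\int_{-2T}^{2T}\Big|\sum b_NN^{-it}\Big|^2dt\ll\sum(T+N)|b_N|^2\le2D^jj!\sum|b_N|,
$$
and \eqref{eq:L2} follows.

Now apply the Cauchy--Schwarz inequality and \eqref{eq:L2} to the first two runs, and bound the third by $\prod e_{m_i}$. If the runs have lengths $k_1,k_2,k_3$, then $k!\ge k_1!k_2!k_3!$. There are at most $(14\tau)^j/j!$ runs of length $j$ with sum at most $14\tau$. So the total contribution is at most $\Sigma_1^2\Sigma_2$, where
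$$
\Sigma_1=\sum_j\frac{(14C\tau)^j}{(j!)^{3/2}}\le\Big(\sum_j\frac{(14C\tau)^{2j/3}}{j!}\Big)^{3/2}=e^{O(\tau^{2/3})}
$$
and, by \eqref{eq:em},
$$
\Sigma_2=e^{-\eta u/5}\exp\Big(\sum_{m\le12\tau}e^{\eta m}e_m\Big)\le e^{-\eta u/5+O(\sqrt\tau)}.
$$
Finally, $\eta u/5=u^{3/4}/\big(10(36\al)^{1/4}\big)>4u^{3/4}$, which proves the lemma.
\end{proof}

\begin{lemma}[The Stability Lemma]\label{lem:stab}
There is $Q_0=Q_0(\ga,D)$ such that, if $Q\ge Q_0$ and $E\in\E(D)$, then the function $Y=\exp(-E)*\D(\exp E)$ satisfies
$$
|\log(\delta_0-Y)(u)|\le\tfrac12\,\om(u)\qquad(u\ge0).
$$
\end{lemma}

\begin{proof}
By \eqref{eq:triv}, we may write $\D B^+=\sum y_n$ as in Lemma \ref{lem:D}(ii). Fourier inversion gives
\begin{equation}\label{eq:Y}
|Y(u)|\le\sum_{\substack{n,n'\ge0\\u-3\le n+n'\le u+2}}\int_\R|\lt{B^-_{n'}}(it)|\,|\lt{y_n}(it)|\,dt .
\end{equation}
There are $O(1+u)$ terms, and in each of them both factors are $O(e^{C\sqrt u})$.

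Let $u$ be large and $T=e^{3\al u}$. Since $T_n^2/T\ll e^{-\al u}$, the range $|t|>T$ contributes $O(e^{C\sqrt u-\al u})$ to each integral. In the range $|t|\le T$, we use that $n'\ge u/3$ or $n\ge u/3$. In the first case, Lemma \ref{lem:mean} bounds the integral of $|\lt{B^-_{n'}}|$ by $O(\om(u)^2)$. In the second case, it bounds the integral of $|\lt{y_n}|$ by $O(\om(u)^2+e^{-u/(3\la)})$. Hence, uniformly in $Q$,
$$
|Y(u)|\ll e^{C\sqrt u}\om(u)^2 .
$$

Given $\ep>0$, there is thus $u_0$, independent of $Q$ and $E$, such that $|Y(u)|\le\ep\,\om(u)$ for $u\ge u_0$. If $u\le u_0$ and $\frac14\log Q>u_0+2$, then only the second term in Lemma \ref{lem:D}(ii) enters \eqref{eq:Y}, and $Y(u)\ll_{u_0}Q^{-1/\la}$. So $|Y|\le\ep\,\om$ everywhere once $Q$ is large.

For $0\le v\le u/2$ we have $v^{3/4}+(u-v)^{3/4}\ge u^{3/4}+\frac14v^{3/4}$. It follows that $\om*\om\le C_1\om$ for an absolute constant $C_1$. Therefore $|Y^{*k}|\le\ep^kC_1^{k-1}\om$, and a small $\ep$ finishes the proof.
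\end{proof}

\section{Proof of Theorems \ref{thm:galois}, \ref{thm:signs} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $\chi\in\X$, let $\D_\chi$ be the operator built from $\ga_\chi,\kappa,Q_\chi,W_\chi$. A sequence $(\Fr_p)$ determines measures $P_\chi$ of the form \eqref{eq:E1}, with $c_{p,j}=\chi(\Fr_p^j)$ for $p\notin S$ and $c_{p,j}=\sum_i\beta_{p,\chi,i}^j$ for $p\in S$. The Euler product in the theorem is $(\exp P_\chi)^\sim(s-1)$. Constants may depend on $G$, $n_0$ and the $\ga_\chi$. Until the last step they do not depend on the remaining data.

\smallskip
\emph{Step 1: the signal.} We drop $\chi$ from the notation. By Lemma \ref{lem:D}(i), for $u\le U$,
$$
|\D^k(\exp P)(u)|\le C(U,Q)^k\,|\exp P|([0,U])\,\frac{u^{k-1}}{(k-1)!}.
$$
So $y=\sum_{k\ge1}\D^k(\exp P)$ is a continuous function, and $B=\exp P+y$ satisfies $\D B=y$. Define
$$
g=-\log\big(\delta_0+\exp(-P)*y\big).
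$$
Then
\begin{equation}\label{eq:key}
\exp P=B-\D B,\qquad B=\exp(P-g).
\end{equation}
Convolving the first identity with $\exp(g-P)$, we obtain
\begin{equation}\label{eq:loop}
g=\log\big(\delta_0-\exp(g-P)*\D\exp(P-g)\big).
\end{equation}
The function $g=g_\chi$ is continuous, $g_\chi(0)=0$, and $g_{\ov\chi}=\ov{g_\chi}$. Most importantly, $g_\chi(u)$ depends only on the classes $\Fr_p$ with $\log p<u$. We let $g^\flat_\chi(u)=g_\chi(u)$ if $|g_\chi(u)|\le\om(u)$, and $g^\flat_\chi(u)=0$ otherwise.

\smallskip
\emph{Step 2: the random choice.} For each $m\ge1$, split $(m-1,m]$ into $\lceil e^{m/3}\rceil$ equal half-open intervals, called cells. For a cell $\Delta\subset(m-1,m]$, let $\Delta^-$ be the preceding cell and put
$$
H(\Delta)=\sum_{\log p\in\Delta,\ p\notin S}\frac1p .
$$
Ingham's theorem \cite{In} states that $\pi(x+x')-\pi(x)\sim x'/\log x$ when $x^\theta\le x'\le x$, for any fixed $\theta>5/8$. Here $x'\asymp x^{2/3}$, so $H(\Delta)\gg e^{-m/3}/m$ for large $m$. For $m\ge m_0$ set
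$$
b_\chi(\Delta)=\frac1{H(\Delta)}\int_{\Delta^-}g^\flat_\chi(u)\,du,\qquad\text{so that}\qquad|b_\chi(\Delta)|\ll m\,\om(m).
$$
We fix $m_0$ so large that $\sum_\chi\chi(1)|b_\chi(\Delta)|\le1/2$ for $m\ge m_0$, and we set $b_\chi(\Delta)=0$ for $m<m_0$.

The numbers $b_\chi(\Delta)$ depend only on the primes in earlier cells. We may therefore treat the cells in increasing order. Given the earlier choices, choose the classes $\Fr_p$ with $\log p\in\Delta$, $p\notin S$, independently with law
$$
\mathrm{Prob}(\Fr_p=\mathcal C)=\frac{|\mathcal C|}{|G|}\Big(1+\sum_{\chi\in\X}b_\chi(\Delta)\,\ov{\chi(\mathcal C)}\Big).
$$
The bracket is real, because $b_{\ov\chi}=\ov{b_\chi}$, and it lies in $[1/2,3/2]$. By the orthogonality of characters, this is a probability law and $\chi(\Fr_p)$ has conditional mean $b_\chi(\Delta)$. Thus the numbers
$$
X_{p,\chi}=\chi(\Fr_p)-b_\chi(\Delta)\qquad(\log p\in\Delta,\ p\notin S)
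$$
are bounded martingale differences.

\smallskip
\emph{Step 3: the rounding error.} We show that, for a suitable constant $D$ and with probability at least $1/2$, all the measures $E_\chi=P_\chi-g^\flat_\chi$ lie in $\E(D)$. Only \eqref{eq:E2} needs proof, and for $m<m_0$ it is trivial. For $m\ge m_0$ we split $E_\chi^m$ into three parts.

The first part comes from the primes of $S$ and the powers $p^j$ with $j\ge2$. Its total variation is $O(e^{-m/2})$.

The second part is
$$
\sum_{\Delta\subset(m-1,m]}\Big(\int_{\Delta^-}g^\flat_\chi\Big)\nu_\Delta-g^\flat_\chi\mathbf 1_{(m-1,m]},\qquad\nu_\Delta=\frac1{H(\Delta)}\sum_{\log p\in\Delta,\ p\notin S}\frac{\delta_{\log p}}p .
$$
Its total variation is $O(\om(m))$. Each $\nu_\Delta$ is a probability measure on $\Delta$. So, apart from two boundary cells, the sum is obtained from $g^\flat_\chi\mathbf 1_{(m-1,m]}$ by moving mass a distance $O(e^{-m/3})$. The transform of the second part at $it$ is therefore $O((1+|t|)e^{-m/3})$.

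The third part has transform
$$
M_m(t)=\sum_{m-1<\log p\le m}X_{p,\chi}\,p^{-1-it}.
$$
Azuma's inequality \cite{Az} says that a real martingale starting at $0$, with increments bounded by $c_i$, ends at a value of modulus above $x$ with probability at most $2\exp(-x^2/(2\sum c_i^2))$. Here $\sum c_i^2\ll e^{-m}$. Applying the inequality to real and imaginary parts, we find $c>0$ such that
$$
\mathrm{Prob}\Big(|M_m(t)|>D_0e^{-m/3}\sqrt{\log(2+|t|)}\Big)\le4\,(2+|t|)^{-cD_0^2e^{m/3}}.
$$
For large $D_0$, the sum of these probabilities over all $\chi$, $m$ and $t\in e^{-m}\Z$ is at most $1/2$. Since $|M_m'|\ll m$, the bound extends from $e^{-m}\Z$ to all real $t$, with a larger constant. This proves the claim. We call the resulting event $\Omega$.

\smallskip
\emph{Step 4: conclusion.} Let $Q_0$ be the largest of the numbers $Q_0(\ga_\chi,D)$ of Lemma \ref{lem:stab}. This is legitimate because $D$ does not depend on the $Q_\chi$. We claim that on $\Omega$ we have $|g_\chi|\le\om$ everywhere.

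If not, continuity gives a first point $U>0$ with $|g_\chi(U)|=\om(U)$. On $[0,U]$ we then have $g_\chi^\flat=g_\chi$, that is, $E_\chi=P_\chi-g_\chi$. The right side of \eqref{eq:loop} at $U$ depends only on the restriction of $P_\chi-g_\chi$ to $[0,U]$. So Lemma \ref{lem:stab} gives $|g_\chi(U)|\le\om(U)/2$, a contradiction.

Hence the measure $B$ in \eqref{eq:key} equals $\exp E_\chi$ and satisfies \eqref{eq:triv}. By \eqref{eq:key} and Lemma \ref{lem:D}(iii), the function $\Lambda(s,\chi)$ is entire, decays exponentially in vertical strips, and satisfies
$$
\Lambda(s,\chi)=W_\chi\,\ov{\Lambda(\kappa-\ov s,\chi)}=W_\chi\Lambda(\kappa-s,\ov\chi).
$$
For $\sigma\ge2$ it is $O(e^{C|s|\log|s|})$ by \eqref{eq:adm}, so its order is at most one.

Azuma's inequality and the Borel--Cantelli lemma give $\sum_{p\le x}X_{p,\chi}=O(x^{2/3})$ almost surely. The means $b_\chi(\Delta)$ contribute
$$
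\ll\sum_{p\le x}(\log p)\,\om(\log p)\ll x\,\om(\log x)
$$
to $\sum_{p\le x}\chi(\Fr_p)$, which proves the last estimate of the theorem. Finally, $|\mathcal C|\le|G|/2$ for every class, so each conditional probability in Step 2 is at most $3/4$. The law of $(\Fr_p)$ thus has no atoms, and a Borel set of positive probability contains continuum many sequences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
Let $q(s)=\prod_{\rho\in Z}(s-\rho)$. This is a real polynomial of even degree with $q(1-s)=q(s)$. For $\chi\in\X$, afforded by $V$, take
$$
\ga_\chi(s)=\frac{\Gamma(\frac s2)^{\dim V^{\iota_\infty}}\,\Gamma(\frac{s+1}2)^{\codim V^{\iota_\infty}}}{q(s)},\qquad Q_\chi=\big(\ell^{\codim V^\iota}\pi^{-\chi(1)}\big)^{1/2}.
$$
By \eqref{eq:example}, $\ga_\chi$ is admissible of degree $\chi(1)$. As $G$ is simple, $V$ is faithful, so $\codim V^\iota\ge1$ and $Q_\chi\to\infty$ with $\ell$. Apply Theorem \ref{thm:main} with $\kappa=1$, $S=\{\ell\}$ and $L_\ell(s,\chi)=(1-\ell^{-s})^{-\dim V^\iota}$.

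The function $\Lambda(s,\chi)$ of Theorem \ref{thm:galois} is the one just obtained, multiplied by $q(s)$ and by a positive constant that is the same for $\chi$ and $\ov\chi$. This gives (I) and (III). Property (II) follows by expanding the indicator function of $\mathcal C$ in irreducible characters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signs}]
Take $G=\{\pm1\}$, $S=\emptyset$, $W=\ep$ and $f(p)=\Fr_p$. For (I), apply Theorem \ref{thm:main} with $\kappa=1$ and $\ga(s)=\Gamma(ds/2)/q(s)$, where $q$ is as in the previous proof.

For (II), apply it with $\kappa=1/d$, $\ga(s)=\Gamma(ds/2)$ and $Q=(\pi c^2)^{-d/2}$. The function $\theta(y)=\sum f(n)e^{-\pi c^2n^{2/d}y}$ satisfies
$$
\int_0^\infty\theta(y)\,y^{ds/2}\,\frac{dy}y=\Lambda(s)\qquad(\sigma>1).
$$
Mellin inversion and $\Lambda(s)=\ep\Lambda(1/d-s)$ give $\theta(1/y)=\ep\sqrt y\,\theta(y)$. This says that the even tempered distribution $\ft\mu-\ep\mu$ annihilates $e^{-\pi yx^2}$ for all $y>0$. Differentiating at $y=1$ and using parity, we see that it annihilates every Hermite function. Hence it is zero.
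\end{proof}

\section{Examples of summation formulas}

\subsection{A fake totally real field}
Take $G=A_n$ with $n>10^9$, $\iota_\infty=1$, $\iota$ a $3$-cycle, $Z=\{1/4,3/4\}$ and all $W_\chi=1$. Let $f_{p,1},f_{p,2},\dots$ be the cycle lengths of $\Fr_p$, which add up to $n$. The permutation representation gives
$$
\mathcal Z(s)=(1-\ell^{-s})^{-(n-2)}\prod_{p\ne\ell}\prod_i\big(1-p^{-f_{p,i}s}\big)^{-1}=\zeta(s)L(s,\chi),
$$
where $\chi$ is the standard character of degree $n-1$. The Dirichlet coefficients of $\mathcal Z$ are nonnegative integers, and each of its Euler factors is that of a number field of degree $n$. By Theorem \ref{thm:galois}(II), the series $\sum\chi(\Fr_p)/p$ converges. So $L(1,\chi)\ne0$, and $\mathcal Z$ has a simple pole at $s=1$. The function
$$
s(s-1)\,\ell^s\,\Gamma_\R(s)^n\,\mathcal Z(s)
$$
is entire and invariant under $s\mapsto1-s$, exactly as for a totally real field of discriminant $\ell^2$. Nevertheless, $\mathcal Z(3/4)=0$. Every other proper subgroup of $G$ gives a fake Dedekind zeta function in the same way.

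\subsection{The Guinand--Weil formula}
Let $\chi\in\X$ be as in Theorem \ref{thm:galois}, and put $\Gamma_\chi(s)=\Lambda(s,\chi)/L(s,\chi)$. The usual contour integration \cite[\S5.5]{IK} gives, for $\p\in C_c^\infty(\R)$,
\begin{multline*}
\sum_\rho\ft\p\Big(\frac{i(\rho-1/2)}{2\pi}\Big)-2\int_\R\ft\p(\xi)\,\re\frac{\Gamma_\chi'}{\Gamma_\chi}\big(\tfrac12+2\pi i\xi\big)\,d\xi\\
=-\sum_p\sum_{j\ge1}\frac{\log p}{p^{j/2}}\Big(\chi(\Fr_p^j)\,\p(j\log p)+\ov{\chi(\Fr_p^j)}\,\p(-j\log p)\Big).
\end{multline*}
Here $\rho$ runs over the zeros of $\Lambda(s,\chi)$, and $\chi(\Fr_\ell^j)$ stands for $\dim V^\iota$. The frequencies, the possible weights and their statistics, the smooth term and the integer multiplicities are all those of a true Artin $L$-function. Yet some nodes on the left are not real. In large degree, then, no classification that uses only these features can force an explicit formula to be an FS-pair on the real line.

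\subsection{A self-dual crystalline measure with masses $\pm1$}
With $\ep=1$, Theorem \ref{thm:signs}(II) says that
$$
\sum_{n\ge1}f(n)\,\ft\p(cn^{1/d})=\sum_{n\ge1}f(n)\,\p(cn^{1/d})
$$
for every even Schwartz function $\p$. The measure $\mu$ is a Fourier quasicrystal whose masses are $\pm1$ on both sides of the formula. Its support has unbounded density, so it is not a finite sum of Dirac combs. By \cite{OU}, such a support is impossible for positive integer masses. In the terminology of \cite{GV} the measure has degree $\lfloor d\rfloor+1$, so it lies in the range of higher Nevanlinna index that their classification was designed to cover.

\end{document}
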